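\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\III{\operatorname{III}}
\def\II{\operatorname{II}}
\def\HS{\mathrm{HS}}
\def\E{\mathbb{E}}
\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}

\begin{document}

\title{Type III Factors without Simple MASAs.}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $0<\lambda\leq 1$ we exhibit a free Araki-Woods factor of type
III$_\lambda$ that has no simple maximal abelian subalgebra, and none of bounded
multiplicity. No conditional expectation is assumed. The same is proved for the
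II$_\infty$ amplifications of the free group factors.
\end{abstract}
\maketitle

\section{Introduction.}

A maximal abelian subalgebra (MASA) $A$ of a separable factor $M$ is said to be
\emph{simple} if the $A$-$A$ bimodule $L^2(M)$ has a cyclic vector; equivalently,
$A$ and $JAJ$ generate a MASA of $B(L^2(M))$. Cartan subalgebras are simple
\cite{FM}. Whether every factor contains a simple MASA is an old question, usually
attributed to Ambrose and Singer. Ge \cite{Ge} answered it negatively in type II$_1$
by means of Voiculescu's free entropy \cite{V96}, and Dykema \cite{D97} showed that
free group factors have no MASAs of bounded multiplicity either; see
\cite{Hayes,KV,Popa} for later developments. In all of this work the MASA has a
trace-preserving expectation. A MASA of an infinite factor need not have any normal
expectation, and some results in this generality point the other way. Longo
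\cite{L87,L89} proved that every separable infinite factor contains an injective
subfactor $R$ with $R\vee JRJ=B(L^2(M))$, as well as a MASA whose normalizer
generates a subfactor with this property. As far as we know, no infinite factor was
known to be without simple MASAs.

We settle the question for infinite factors. Let $M$ be the type III$_\lambda$ free
Araki-Woods factor $T_\lambda$ of \cite{S97}, $0<\lambda<1$. We prove that
\emph{if $A$ and $B$ are any abelian subalgebras of $M$, then $L^2(M)$ is not
finitely generated as an $A$-$B$ bimodule}. We obtain the same conclusion for a free
Araki-Woods factor of type III$_1$, and for $L(\mathbb F_t)\otimes B(\ell^2)$. Type
III$_0$ is not treated. The word ``abelian'' cannot be replaced by ``type I'', since
a unital copy of $B(\ell^2)$ has a cyclic vector in every separable representation.

The starting point is the method by which Shlyakhtenko \cite{S00} showed that
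$T_\lambda$ is prime and has no Cartan subalgebras: translate the hypothesis to the
core, and contradict it there by counting matrix approximations. If a MASA has an
expectation, his argument places it in a centralizer isomorphic to
$L(\mathbb F_\infty)$, and \cite{Ge,D97} apply. Without an expectation, the
translation yields a statement about a vector spread over $L$ corners of the core.
The traces of these corners grow geometrically, and we have no control over $L$.
Counting handles one corner at a time, but the contributions of different corners
could interfere. The new ingredient is Proposition \ref{prop:correction}, which makes
these contributions almost orthogonal after a small correction. Its proof iterates
the sampling method of Maurey \cite{Pisier}, in the form used for matrices in
\cite{FKV}. Lemma \ref{lem:gauss} is a variant of Chevet's inequality (see \cite{LT}).

\section{Gaussian matrices avoid patterns.}

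We need three classical facts; see \cite{LT} for the first two and \cite{Ando} for the
third. We write $\|\cdot\|_{S_q}$ for the unnormalized Schatten norms, and
$\|\cdot\|_{\HS}$ when $q=2$. A standard complex Gaussian has independent real and
imaginary parts of variance $1/2$.

\begin{thm}\label{thm:facts}
\begin{enumerate}
\item If two centered real Gaussian processes satisfy
$\E(Z_s-Z_t)^2\leq\E(Z'_s-Z'_t)^2$ for all $s,t$, then $\E\sup Z_t\leq\E\sup Z'_t$.
\item If $f$ is a real $\Lambda$-Lipschitz function of independent standard complex
Gaussians, then $f>\E f+t$ with probability at most $\exp(-t^2/\Lambda^2)$.
\item If $A,B$ are positive matrices, then
$\|A^{1/2}-B^{1/2}\|_{S_4}^4\leq\|A-B\|_{\HS}^2$.
\end{enumerate}
\end{thm}

We also use that the unit ball of a normed space of real dimension $m$ contains an
$\varepsilon$-net with at most $(1+2/\varepsilon)^m$ elements.

Given integers $k,n,N$, let $\cM=M_N(\C)^k$ be the algebra of tuples
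$D=(D_1,\dots,D_k)$. Put
\[
\tr(D)=\frac1{kn}\sum_j\Tr(D_j),\qquad
\rk(D)=\frac1{kn}\sum_j\operatorname{rank}(D_j).
\]
The inner product and the norms $\|D\|_q=\tr(|D|^q)^{1/q}$ refer to this trace, also
for tuples of rectangular matrices. A single matrix multiplies a tuple componentwise.

A \emph{pattern of rank $d$} is a family of orthogonal projections
$\pi_{ii'}\in M_k(\C)$, $1\leq i,i'\leq N$, each of rank at most $d$. We identify it
with the map $\Pi$ on $\cM$ that applies $\pi_{ii'}$ to the vector
$(D_j(i,i'))_{j}\in\C^k$. Thus $\Pi$ is an orthogonal projection, and it commutes with
left and right multiplication by diagonal matrices.

Let $X\in M_n(\C)^k$ be a \emph{Gaussian tuple of size $n$}. By this we mean that its
entries are independent multiples of standard complex Gaussians, with variances at most
$1/n$. Define a random seminorm on $\cM$ by
\[
\Omega(D)=\sup\{|\langle VXW^*,D\rangle|:V,W:\C^n\to\C^N\text{ contractions}\}.
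\]
Throughout this section $k=2^{12\kappa}$, where $\kappa\geq4$ is an integer, and $\Pi$
is a non-random pattern of rank $d\geq1$. The numbers $k,d$ are fixed, $n\to\infty$ and
$N=O(n)$. ``With high probability'' means with probability tending to $1$, and $C$
denotes absolute constants. With high probability $\|X\|_\infty\leq3$; we always work on
this event.

We use two more norms:
\begin{align*}
\nu(D)&=\sup\{|\langle D,Z\rangle|:\|Z\|_1\leq1,\ \|Z\|_\infty\leq1\},\\
\rho(D)&=\min\{\|D'\|_{4/3}+\|D''\|_4:D=D'+D''\}.
\end{align*}
Then $\Omega\leq3\nu$, and $\nu\leq\|\cdot\|_q$ for all $1\leq q\leq\infty$. The dual
norm of $\rho$ is $\max(\|\cdot\|_{4/3},\|\cdot\|_4)$, so that $\rho\leq\|\cdot\|_2$.
Moreover, for every $t>0$,
\begin{equation}\label{eq:cut}
\rho(D)\leq1\quad\Longrightarrow\quad
D=R+E\ \text{ with }\ \|R\|_2\leq 1/t,\ \ \nu(E)\leq t.
\end{equation}
Indeed, let $R$ consist of the part of $D'$ with singular values at most
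$t^{-3}\|D'\|_{4/3}$ and the part of $D''$ with singular values above $t\|D''\|_4$.
These parts have $2$-norms at most $\|D'\|_{4/3}/t$ and $\|D''\|_4/t$. The rest of $D'$
has $1$-norm at most $t\|D'\|_{4/3}$, and the rest of $D''$ has operator norm at most
$t\|D''\|_4$.

Write $D\sim_\varepsilon D'$ if there are contractions $U_1,\dots,U_4\in M_N(\C)$ with
\[
\nu(D-U_1D'U_2)\leq\varepsilon,\qquad \nu(D'-U_3DU_4)\leq\varepsilon.
\]
Multiplication by contractions does not increase $\nu$ or $\Omega$. Hence the errors
add when this relation is composed, and $D\sim_\varepsilon D'$ implies
$\Omega(D)\leq\Omega(D')+3\varepsilon$.

\begin{lem}\label{lem:gauss}
Let $\cR\subset\cM$ be a non-random set with at most $\exp(\gamma n^2)$ elements. With
high probability, $\Omega(R)\leq(3+\sqrt{\gamma+1})\,k^{-1/2}\|R\|_2$ for all $R\in\cR$.
\end{lem}

\begin{proof}
Fix $R$ and let $A=(\sum R_jR_j^*)^{1/2}$, $B=(\sum R_j^*R_j)^{1/2}$. Both have
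Hilbert-Schmidt norm $\sqrt{kn}\,\|R\|_2$. The process
$Z_{V,W}=\sqrt n\operatorname{Re}\sum_j\Tr(R_j^*VX_jW^*)$ satisfies
\begin{align*}
\E(Z_{V,W}-Z_{V',W'})^2&\leq\tfrac12\sum_j\|V^*R_jW-V'^*R_jW'\|_{\HS}^2\\
&\leq\|A(V-V')\|_{\HS}^2+\|B(W-W')\|_{\HS}^2 .
\end{align*}
Compare it with $\sqrt2\operatorname{Re}(\Tr(G^*AV)+\Tr(G'^*BW))$, where $G,G'$ are
independent standard complex Gaussian $N\times n$ matrices. We have
$\E\|AG\|_{S_1}\leq\sqrt n\,\E\|AG\|_{\HS}\leq n\|A\|_{\HS}$, and similarly for $B$. So
Theorem \ref{thm:facts}(1) gives $\E\sup Z_{V,W}\leq2\sqrt2\,n\sqrt{kn}\,\|R\|_2$, whence
$\E\,\Omega(R)\leq3k^{-1/2}\|R\|_2$. As a function of the underlying standard Gaussians,
$\Omega(R)$ has Lipschitz constant at most $\|R\|_2/(n\sqrt k)$. By Theorem
\ref{thm:facts}(2), the stated bound fails for $R$ with probability at most
$\exp(-(\gamma+1)n^2)$. Now sum over $\cR$.
\end{proof}

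We next describe how to \emph{sample $m$ rows} of a nonzero matrix $F$ with rows
$F_1,\dots,F_N$. Choose positive integers $b_i\geq N\|F_i\|^2/\|F\|_{\HS}^2$ with sum
$2N$, and put $\omega_i=b_i/2N$. Draw $i_1,\dots,i_m$ independently with law $\omega$.
Let $S\geq0$ be the diagonal matrix with
\[
S^2=\frac1m\sum_{t=1}^m\omega_{i_t}^{-1}e_{i_ti_t}.
\]
Then $\E S^2=1$, and always $\|SF\|_{\HS}^2\leq2\|F\|_{\HS}^2$. For every matrix $H$ with
$N$ rows, independence gives
\begin{equation}\label{eq:var}
\E\|F^*(S^2-1)H\|_{\HS}^2\leq\frac1m\sum_i\frac{\|F_i\|^2\|H_i\|^2}{\omega_i}
\leq\frac2m\|F\|_{\HS}^2\|H\|_{\HS}^2 .
\end{equation}
The matrix $S$ has at most $m$ nonzero entries. The set $\cS_m$ of all its possible
values, for all $F$, has at most $(2N(m+1))^N$ elements.

\begin{lem}\label{lem:one}
With high probability, $\Omega(D)\leq C\sqrt d\,4^{-\kappa}\|D\|_2$ for all $D$ in the
range of $\Pi$.
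\end{lem}

\begin{proof}
Let $K=2^{4\kappa}$ and $m=Kn$. Suppose that $D=\Pi D$, $\|D\|_2=1$, and let $V,W$ be
nonzero contractions. Sample $m$ rows of $V$. By \eqref{eq:var} and Markov's inequality,
some $S$ satisfies
\[
\|V^*(S^2-1)V\|_{\HS}^2\leq\frac{8n}K,\qquad
\|V^*(S^2-1)D\|_2^2\leq\frac8K,\qquad\|SD\|_2\leq2 .
\]
Let $\hat V$ be the contraction obtained from $SV$ by replacing each singular value $s$
with $\min(s,1)$. Since $(s-1)_+\leq(s^2-1)_+$ and $V^*V\leq1$, the first inequality
gives $\|SV-\hat V\|_{\HS}^2\leq8n/K$. Now
\[
V^*D=\hat V^*SD+(SV-\hat V)^*SD-V^*(S^2-1)D .
\]
The second term has $1$-norm at most $2\sqrt{8/K}$, and the third has $2$-norm at most
$\sqrt{8/K}$. Therefore
\[
|\langle VXW^*,D\rangle|\leq|\langle\hat VXW^*,SD\rangle|+CK^{-1/2}.
\]
Repeating this on the right, we find $S'\in\cS_m$ with $\|SDS'\|_2\leq4$ and
\[
|\langle VXW^*,D\rangle|\leq\Omega(SDS')+CK^{-1/2}.
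\]

The tuple $SDS'$ is in the range of $\Pi$, and is supported on at most $m$ rows and $m$
columns. So it lies in one of at most $4^N$ fixed subspaces of complex dimension at most
$dm^2$. Choose a $\frac12$-net in the unit ball of each of them. For large $n$ these nets
together have at most $\exp(4dK^2n^2)$ elements. Since $\Omega$ is a seminorm, Lemma
\ref{lem:gauss} shows that with high probability $\Omega\leq CK\sqrt{d/k}$ on all these
unit balls. Finally, $K/\sqrt k=K^{-1/2}=4^{-\kappa}$.
\end{proof}

\begin{lem}\label{lem:sample}
Let $D\in\cM$, let $(Y_r)$ be a finite family in $\cM$, and let $0<\theta\leq1$,
$m\geq1$. There are $S,S'\in\cS_m$ such that
\[
\sum_r\|SY_rS'\|_2^2\leq(1+\theta)^2\sum_r\|Y_r\|_2^2
\]
and $SDS'\sim_\varepsilon D$, where $\varepsilon=4(kn/\theta m)^{1/4}\|D\|_2$.
\end{lem}

\begin{proof}
Sample $m$ rows of the $N\times kN$ matrix $F=(D_1,\dots,D_k)$; if $D=0$, sample from any
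nonzero matrix instead. Let $\Delta=\|F^*(S^2-1)F\|_{\HS}^2$ and
$\Delta_0=2k^2n^2\|D\|_2^4/m$. By \eqref{eq:var}, the random variable
\[
\frac{\sum\|SY_r\|_2^2}{\sum\|Y_r\|_2^2}+\theta\frac{\Delta}{\Delta_0}
\]
has mean at most $1+\theta$ (we read $0/0$ as $0$). Hence for some $S$ we have
$\sum\|SY_r\|_2^2\leq(1+\theta)\sum\|Y_r\|_2^2$ and $\Delta\leq2\Delta_0/\theta$.

Take polar decompositions $F=u|F|$, $SF=v|SF|$ and put $U=uv^*$. Then
\[
F-USF=u(|F|-|SF|),\qquad SF-U^*F=v(|SF|-|F|).
\]
By Theorem \ref{thm:facts}(3), both have $S_4$-norm at most $\Delta^{1/4}$. For any row
$E=(E_1,\dots,E_k)$ we have $\sum\|E_j\|_{S_4}^4\leq\|E\|_{S_4}^4$. Since
$\nu\leq\|\cdot\|_4$, we get $SD\sim_{\varepsilon'}D$ with
\[
\varepsilon'=(4kn/\theta m)^{1/4}\|D\|_2\geq(\Delta/kn)^{1/4}.
\]
Apply the same argument to the adjoints of $SD$ and $SY_r$ to find $S'$. As
$\|SD\|_2\leq\sqrt2\|D\|_2$, the total error is at most
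$(1+\sqrt2)\varepsilon'\leq\varepsilon$.
\end{proof}

The following lemma concerns $\Pi Y$ when $Y$ has small rank but may have very large
$2$-norm. The point is that the bound involves only $\rho(\Pi Y)$, so that cancellations
between the pieces of $Y$ are not lost.

\begin{lem}\label{lem:chain}
With high probability the following holds. If $Y=\sum_{s\geq\kappa}Y_s$, where
\[
\rk(Y_s)\leq2^{-100s},\qquad\sum_s16^{-s}\|Y_s\|_2^2\leq1,\qquad\rho(\Pi Y)\leq1,
\]
then $\Omega(\Pi Y)\leq C4^{-\kappa}$.
\end{lem}

\begin{proof}
Let $s^*$ be the largest integer with $2^{-100s^*}kn\geq1$. Then $Y_s=0$ for $s>s^*$, and
$s^*=O(\log n)$. For $\kappa\leq s\leq s^*$ put $m_s=2^{35s}n$, and note that
$k\leq2^{12s}$. We first construct a small set of tuples that depends on neither $X$ nor
$Y$.

Given $S,S'\in\cS_{m_s}$, consider the tuples $Z$ that are supported on the nonzero rows
of $S$ and the nonzero columns of $S'$, and satisfy $\rk(Z)\leq2^{-100s}$ and
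$\|Z\|_2\leq2\cdot4^s$. The row $(Z_1,\dots,Z_k)$ has rank at most
$r_s=\lfloor2^{-100s}kn\rfloor$. So it is the product of an $m_s\times r_s$ contraction
and an $r_s\times km_s$ matrix with the same Hilbert-Schmidt norm as the row. Taking nets
for the two factors, we obtain a set $\mathcal E_s(S,S')\subset\cM$ that approximates
every such $Z$ within $4^{-s}$ in $2$-norm, with
\[
\log|\mathcal E_s(S,S')|\leq4km_sr_s\log(10\cdot16^s)\leq16s\,2^{-41s}n^2\leq2^{-s}n^2 .
\]
For each $Z\in\cM$ fix a tuple $\Phi_s(Z)$ that minimizes $\nu(Z-R)$ among all $R$ with
$\|R\|_2\leq2\cdot4^s$. Put $\cR_{s^*}=\{0\}$ and
\[
\cR_{s-1}=\{\Phi_s(SRS'+\Pi Z):R\in\cR_s,\ S,S'\in\cS_{m_s},\ Z\in\mathcal E_s(S,S')\}.
\]
Since $\log|\cS_{m_s}|=O(n\log n)$, we have $|\cR_{\kappa-1}|\leq\exp(n^2)$ for large
$n$. We may assume that the conclusion of Lemma \ref{lem:gauss} holds for
$\cR_{\kappa-1}$.

Now let $Y$ be as in the statement, and $D=\Pi Y$. We claim that for
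$s=s^*,s^*-1,\dots,\kappa-1$ there are $R\in\cR_s$ and tuples $Y'_r$,
$\kappa\leq r\leq s$, such that
\begin{enumerate}
\item[(a)] $\rk(Y'_r)\leq2^{-100r}$ and
$\sum_{r\leq s}16^{-r}\|Y'_r\|_2^2\leq\prod_{t>s}(1+2^{-t})^2$;
\item[(b)] $D_s=R+\Pi\sum_{r\leq s}Y'_r$ satisfies $D_s\sim_{3\cdot4^{-s}}D$.
\end{enumerate}
For $s=s^*$ take $R=0$ and $Y'_r=Y_r$.

Suppose the claim holds for some $s\geq\kappa$. The products in (a) never exceed $4$, so
$\|Y'_r\|_2\leq2\cdot4^r$. Also $\|R\|_2\leq8\cdot4^s$, and hence
$\|D_s\|_2\leq11\cdot4^s$. Apply Lemma \ref{lem:sample} to $D_s$ and the family
$(4^{-r}Y'_r)$, with $\theta=2^{-s}$ and $m=m_s$. The error is at most
$44\cdot2^{-11s/2}\cdot4^s\leq4^{-s}$, because $s\geq4$. The tuples $Y''_r=SY'_rS'$,
$r<s$, satisfy (a) for $s-1$. Moreover $\|Y''_r\|_2\leq2\cdot4^r$ for all $r\leq s$, and
\[
SD_sS'=SRS'+\Pi\sum_{r\leq s}Y''_r ,
\]
since $\Pi$ commutes with diagonal matrices. Choose $Z\in\mathcal E_s(S,S')$ within
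$4^{-s}$ of $Y''_s$, and put
\[
Z'=SRS'+\Pi Z,\qquad D'=Z'+\Pi\sum_{r<s}Y''_r .
\]
Then $D'\sim_{5\cdot4^{-s}}D$. Apply \eqref{eq:cut} to $D$ with $t=4^{-s}$. It follows
that $D'$ is within $\nu$-distance $6\cdot4^{-s}$ of a tuple of $2$-norm at most $4^s$.
As $\sum_{r<s}\|Y''_r\|_2\leq4^s$, the tuple $Z'$ is within the same distance of a tuple
of $2$-norm at most $2\cdot4^s$. Therefore
\[
\nu(Z'-\Phi_s(Z'))\leq6\cdot4^{-s}.
\]
So $D_{s-1}=\Phi_s(Z')+\Pi\sum_{r<s}Y''_r$ satisfies $D_{s-1}\sim_{11\cdot4^{-s}}D$.
This gives (b) for $s-1$, and proves the claim.

For $s=\kappa-1$ we obtain $R\in\cR_{\kappa-1}$ with $\|R\|_2\leq2\cdot4^\kappa$ and
$R\sim_{12\cdot4^{-\kappa}}D$. Hence
\[
\Omega(D)\leq5k^{-1/2}\cdot2\cdot4^\kappa+36\cdot4^{-\kappa}\leq C4^{-\kappa}.\qedhere
\]
\end{proof}

Let $p=100/51$, and let $p'=100/49$ be the conjugate exponent.

\begin{prop}\label{prop:correction}
Let $\varepsilon=C\sqrt d\,2^{-\kappa}$, for a suitable absolute constant $C$. With high
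probability, for all contractions $V,W:\C^n\to\C^N$ there is $w\in\cM$ such that
\[
\|w\|_{4/3}\leq\varepsilon,\qquad\|w\|_4\leq\varepsilon,\qquad
\|\Pi(VXW^*-w)\|_{p'}\leq\varepsilon .
\]
\end{prop}

\begin{proof}
Assume the conclusions of Lemmas \ref{lem:one} and \ref{lem:chain}. We first show that
\begin{equation}\label{eq:primal}
\Omega(\Pi Y)\leq\varepsilon\,(\rho(\Pi Y)+\|Y\|_p)\qquad\text{for all }Y\in\cM .
\end{equation}
Suppose that $\rho(\Pi Y)+\|Y\|_p=1$. List the singular values of all the components of
$Y$ together, as $t_1\geq t_2\geq\cdots$. Then $t_i\leq(i/kn)^{-1/p}$. For $s\geq\kappa$,
let $Y_s$ be the part of the singular value decomposition with
\[
2^{-100(s+1)}<i/kn\leq2^{-100s},
\]
and let $Y_0$ be the part with $i/kn>2^{-100\kappa}$. Then $\rk(Y_s)\leq2^{-100s}$.
Writing $t_i^2=t_i^{2-p}t_i^p$, with $(2-p)/p=1/50$, we get
\[
\|Y_s\|_2\leq2^{s+1},\qquad\|Y_0\|_2\leq2^\kappa .
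\]
Lemma \ref{lem:one} gives $\Omega(\Pi Y_0)\leq C\sqrt d\,2^{-\kappa}$. Furthermore
$\rho(\Pi(Y-Y_0))\leq1+2^\kappa$, so Lemma \ref{lem:chain} applies to
$2^{-\kappa-1}(Y-Y_0)$. It gives $\Omega(\Pi(Y-Y_0))\leq C2^{-\kappa}$, and
\eqref{eq:primal} follows.

Let $\eta=VXW^*$, and give $\cM\oplus\cM$ the norm $\rho(D)+\|Y\|_p$. By
\eqref{eq:primal}, the functional $(\Pi Y,Y)\mapsto\langle\Pi Y,\eta\rangle$ has norm at
most $\varepsilon$ on the subspace where it is defined. The Hahn-Banach theorem yields
$w$ and $z$ with $\|w\|_{4/3},\|w\|_4,\|z\|_{p'}\leq\varepsilon$ and
\[
\langle\Pi Y,\eta\rangle=\langle\Pi Y,w\rangle+\langle Y,z\rangle\qquad\text{for all }Y.
\]
This says that $z=\Pi(\eta-w)$.
\end{proof}

\begin{thm}\label{thm:matrix}
Given $0<\lambda<1$, $d\geq1$ and $\delta>0$, there is an integer $k$ with the following
property. Fix any $L\geq1$. Let $n_1,\dots,n_L$ and $N$ tend to infinity, with
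$N=O(n_a)$ for each $a$, and $n_a\leq2\lambda^{b-a}n_b$ for $a\leq b$. Let $X^{(a)}$ be a
Gaussian $k$-tuple of size $n_a$, and let $\Pi$ be a pattern of rank $d$ on $M_N(\C)^k$.
Then with high probability, for all contractions $V_a,W_a:\C^{n_a}\to\C^N$, the tuple
$\eta=\sum_{a=1}^Ln_a^{-1/2}V_aX^{(a)}W_a^*$ satisfies
\[
\frac1k\sum_j\|(\Pi\eta)_j\|_{\HS}^2\leq\delta L .
\]
\end{thm}

\begin{proof}
Take $k=2^{12\kappa}$ so large that $\varepsilon\leq1$ in Proposition
\ref{prop:correction}. Apply that proposition with $n=n_a$, for each $a$. Writing
$\eta_a=V_aX^{(a)}W_a^*$, we get tuples $w_a$ and $z_a=\Pi(\eta_a-w_a)$. In the norms
normalized by $n_a$ we have $\|\eta_a\|_p\leq3$, and $\|w_a\|_p\leq\varepsilon$ by
interpolation.

Put $(D,D')=\frac1k\sum_j\Tr(D_j'^*D_j)$, and let $a\leq b$. Since $z_b$ is in the range
of $\Pi$, we have $(z_a,z_b)=(\eta_a-w_a,z_b)$. H\"older's inequality gives
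\begin{align*}
\frac{|(z_a,z_b)|}{\sqrt{n_an_b}}
&\leq\frac{4n_a^{1/p}\cdot\varepsilon n_b^{1/p'}}{\sqrt{n_an_b}}
=4\varepsilon\Big(\frac{n_a}{n_b}\Big)^{1/100},\\
\frac{|(w_a,w_b)|}{\sqrt{n_an_b}}
&\leq\frac{\varepsilon n_a^{3/4}\cdot\varepsilon n_b^{1/4}}{\sqrt{n_an_b}}
=\varepsilon^2\Big(\frac{n_a}{n_b}\Big)^{1/4}.
\end{align*}
Summing over $a$ and $b$, we see that each of $\sum n_a^{-1/2}z_a$ and
$\sum n_a^{-1/2}w_a$ has squared norm at most $C\varepsilon L/(1-\lambda^{1/100})$ for
this inner product. But
\[
\Pi\eta=\sum_an_a^{-1/2}z_a+\Pi\sum_an_a^{-1/2}w_a .
\]
So it suffices to choose $\kappa$ large, in terms of $\lambda$, $d$ and $\delta$ only.
\end{proof}

\section{$T_\lambda$ has no simple MASAs.}

We use the following description of $T_\lambda$ and of its discrete core. Part (1) is due
to Shlyakhtenko \cite{S97} (see also \cite{Vaes}). Part (2) is the dual form of the
discrete decomposition \cite{Connes,Takesaki}.

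\begin{thm}\label{thm:core}
Let $0<\lambda<1$ and $k\geq1$. On the full Fock space over a Hilbert space with
orthonormal basis $f_1,f'_1,\dots,f_k,f'_k,g,g'$, put
\[
x_j=\ell(f_j)+\ell(f'_j)^*,\qquad c=\ell(g)+\sqrt\lambda\,\ell(g')^* .
\]
Let $M=W^*(x_1,\dots,x_k,c)$, with vacuum state $\phi$.
\begin{enumerate}
\item For every $k$, $M\cong T_\lambda$. The state $\phi$ is faithful and its modular
group is periodic. Each $y\in M$ thus has Fourier components $y_m$, $m\in\mathbb Z$, with
$\phi(y_mz)=\lambda^m\phi(zy_m)$ for all $z\in M$. The $x_j$ are homogeneous of degree
$0$, and $c$ is homogeneous of degree $1$.
\item The crossed product $\cN$ of $M$ by this circle action is generated by $M$ and
orthogonal projections $e_a$, $a\in\mathbb Z$, with sum $1$. It has a faithful normal
semifinite trace $\tau$, and for all $y\in M$,
\[
e_bye_a=y_{b-a}e_a,\qquad\tau(ye_a)=\lambda^{-a}\phi(y).
\]
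\end{enumerate}
\end{thm}

Each corner $e_a\cN e_a$ is a copy of the centralizer $M^\phi$. The next lemma recovers
the bimodule $L^2(M)$ from long strings of these corners. Let $\xi\in L^2(M)$ be the
vector representing $\phi$.

\begin{lem}\label{lem:fejer}
Let $h_L=\sum_{a=1}^L\lambda^{a/2}e_a$. For all $y,z\in M$,
\[
\lim_{L\to\infty}\frac1L\tau(h_Lyh_Lz)=\langle y\xi z,\xi\rangle .
\]
\end{lem}

\begin{proof}
We have $\tau(e_bye_az)=\lambda^{-b}\phi(yz_{a-b})$ and $\xi z_m=\lambda^{m/2}z_m\xi$.
Hence
\[
\frac1L\tau(h_Lyh_Lz)=\sum_{|m|<L}\Big(1-\frac{|m|}L\Big)\lambda^{m/2}\phi(yz_m)
=\langle y\xi z^{(L)},\xi\rangle,
\]
where $z^{(L)}$ is the Fej\'er mean of $z$. These means converge $\sigma$-weakly to $z$.
\end{proof}

Let $(P_\alpha)_{\alpha\leq r}$ and $(Q_\beta)_{\beta\leq r}$ be partitions of unity by
projections of $M$. Let $\pi_{\alpha\beta}\in M_k(\C)$ be projections of rank at most $d$.
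For any $M$-$M$ bimodule $\mathcal H$, give $\mathcal H^k$ the norm
$\|\zeta\|^2=\frac1k\sum\|\zeta_j\|^2$. The formula
\begin{equation}\label{eq:Pi}
(\Pi\zeta)_{j'}=\sum_{\alpha,\beta,j}\pi_{\alpha\beta}(j',j)\,P_\alpha\zeta_jQ_\beta
\end{equation}
defines an orthogonal projection on $\mathcal H^k$.

\begin{prop}\label{prop:transfer}
Let $k$ be given by Theorem \ref{thm:matrix} for $\lambda$, $d$ and $\delta=1/4$. Let
$\zeta=(x_1\xi,\dots,x_k\xi)$, a unit vector in $L^2(M)^k$. Then $\|\Pi\zeta\|^2\leq1/4$
for every $\Pi$ of the form \eqref{eq:Pi}.
\end{prop}

\begin{proof}
Fix $L$, and write $h=h_L$ and $\chi=e_1+\dots+e_L$. In $L^2(\cN)^k$ we have
\begin{equation}\label{eq:quad}
\|\Pi(x_jh)_j\|^2=\frac1k\sum_{\alpha,\beta,j,j'}\pi_{\alpha\beta}(j',j)\,
\tau(hx_{j'}^*P_\alpha x_jhQ_\beta).
\end{equation}
By Lemma \ref{lem:fejer}, this quantity divided by $L$ tends to $\|\Pi\zeta\|^2$. So it is
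enough to bound it by $L/4$.

The elements $x_jh$ lie in the finite algebra $\chi\cN\chi$. Let $v$ and $w$ be the columns
with entries $(\chi P_\alpha\chi)^{1/2}$ and $(\chi Q_\beta\chi)^{1/2}$. They are
contractions, and \eqref{eq:quad} equals
\begin{equation}\label{eq:dilated}
\|\Pi(vx_jhw^*)_j\|^2 .
\end{equation}
Here $\Pi$ acts on $k$-tuples of $r\times r$ matrices over $\chi\cN\chi$, by applying
$\pi_{\alpha\beta}$ to the $(\alpha,\beta)$ entries.

We now approximate $\chi\cN\chi$ by matrices. For $a\in\mathbb Z$ let
$n_a=\lceil\lambda^{-a}n\rceil$, and let $E_a$ be the projection of $\bigoplus_a\C^{n_a}$
onto the $a$-th summand. Choose matrices $X^{(a)}_j\in M_{n_a}(\C)$ and
$G^{(a)}:\C^{n_a}\to\C^{n_{a+1}}$ with independent complex Gaussian entries, of variances
$1/n_a$ and $1/n_{a+1}$ respectively. Put $X_j=\sum_aX_j^{(a)}$ and $G=\sum_aG^{(a)}$.

If $u$ is a $*$-monomial, then $u(X,G)E_a$ involves only finitely many blocks, and their
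norms are at most $3$ with high probability. By the Gaussian moment expansion
\cite{V91,S96}, $\frac1n\Tr(u(X,G)E_a)$ converges in probability to $\lambda^{-a}$ times a
sum over the non-crossing pairings that join each letter of $u$ to an adjoint of it. A
pair in which $G$ stands to the left of $G^*$ has weight $\lambda$; all other pairs have
weight $1$. The same sum computes the vacuum expectation of $u(x,c)$. Thus
\[
\frac1n\Tr(u(X,G)E_a)\longrightarrow\lambda^{-a}\phi(u(x,c))=\tau(u(x,c)e_a).
\]

Let $N_0=n_1+\dots+n_L$ and $N=rN_0$. The $\pi_{\alpha\beta}$ define a pattern of rank $d$
on $M_N(\C)^k$, constant on blocks of size $N_0$. By a diagonal argument, choose one
realization of the random matrices for each large $n$, so that all the above limits hold,
every block eventually has norm at most $3$, and the conclusion of Theorem
\ref{thm:matrix} holds. The elements $\chi u(x,c)e_a$, $1\leq a\leq L$, span a weakly dense
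$*$-subalgebra of $\chi\cN\chi$. We therefore get a trace-preserving embedding of
$\chi\cN\chi$ into an ultraproduct of the algebras $(M_{N_0}(\C),\frac1n\Tr)$. It sends
$x_jh$ to the class of $\sum_{a=1}^L\lambda^{a/2}X^{(a)}_j$.

Lift $v$ and $w$ to contractions $V,W:\C^{N_0}\to\C^N$, and let $V_a,W_a$ be their
restrictions to $\C^{n_a}$. Since $\lambda^an_a/n\to1$, the number \eqref{eq:dilated} is
the limit along the ultrafilter of
\[
\frac1k\sum_j\|(\Pi\eta)_j\|_{\HS}^2,\qquad
\eta=\sum_{a=1}^Ln_a^{-1/2}V_aX^{(a)}W_a^* .
\]
By Theorem \ref{thm:matrix}, it is at most $L/4$.
\end{proof}

\begin{thm}\label{thm:main}
Let $0<\lambda<1$, and let $A$ and $B$ be abelian von Neumann subalgebras of $T_\lambda$.
Then $L^2(T_\lambda)$ is not finitely generated as an $A$-$B$ bimodule.
\end{thm}

\begin{proof}
Suppose that $\xi_1,\dots,\xi_d$ generate it. Choose $k$ as in Proposition
\ref{prop:transfer}, and identify $T_\lambda$ with the algebra $M$ of Theorem
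\ref{thm:core}. The vectors $P\xi_lQ$, with $P\in A$ and $Q\in B$ projections, span a dense
subspace. Passing to common refinements, we find partitions of unity $(P_\alpha)$ in $A$
and $(Q_\beta)$ in $B$, and vectors $t^{l\alpha\beta}\in\C^k$, such that
\[
\zeta'_j=\sum_{l,\alpha,\beta}t^{l\alpha\beta}_j\,P_\alpha\xi_lQ_\beta
\]
satisfies $\|\zeta'-\zeta\|<1/2$. Let $\pi_{\alpha\beta}$ be the projection onto the span
of $t^{1\alpha\beta},\dots,t^{d\alpha\beta}$. Then $\Pi\zeta'=\zeta'$, so that
$\|\zeta-\Pi\zeta\|<1/2$ and $\|\Pi\zeta\|^2>3/4$. This contradicts Proposition
\ref{prop:transfer}.
\end{proof}

\begin{cor}
If $A\subset T_\lambda$ is any MASA, then the multiplicity function of $A\vee JAJ$ is not
essentially bounded. In particular, $A$ is not simple.
\end{cor}

\begin{proof}
An abelian von Neumann algebra on a separable Hilbert space has multiplicity at most $d$
if and only if it has a cyclic set of $d$ vectors.
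\end{proof}

\section{Examples of types $\III_1$ and $\II_\infty$.}

Consider the full Fock space over $(L^2[0,1]\oplus L^2[0,1])\otimes\ell^2(\mathbb N)$. For
$f\in L^2[0,1]$, denote by $f_j$ and $f'_j$ its copies in the two summands with index $j$.
Let $\omega$ be the variable on $[0,1]$, and put
\[
c_j(f)=\ell(f_j)+\ell\big((e^{-\omega/2}\bar f\,)'_j\big)^* .
\]
These operators generate the free Araki-Woods factor $T_1$ of the representation with
Lebesgue spectrum on $[-1,1]$ and infinite multiplicity. It is of type III$_1$, and the
modular group of the vacuum state $\phi$ is given by
$\sigma_s(c_j(f))=c_j(e^{-is\omega}f)$; see \cite{S97,Vaes}.

\begin{thm}
Let $M$ be $T_1$, or $L(\mathbb F_t)\otimes B(\ell^2)$ with $1<t\leq\infty$. If $A$ and $B$
are abelian von Neumann subalgebras of $M$, then $L^2(M)$ is not finitely generated as an
$A$-$B$ bimodule. In particular, $M$ has no simple MASA.
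\end{thm}

\begin{proof}
In view of the proof of Theorem \ref{thm:main}, it suffices to find, for each $d$, an
integer $k$ and a unit vector $\zeta\in L^2(M)^k$ such that $\|\Pi\zeta\|^2\leq1/4$ for
every $\Pi$ of the form \eqref{eq:Pi}.

First let $M=L(\mathbb F_t)\otimes B(\ell^2)$, and take $k$ from Theorem \ref{thm:matrix}
with $\lambda=1/2$, $\delta=1/4$. By the amplification formula
$L(\mathbb F_t)^s\cong L(\mathbb F_{1+(t-1)/s^2})$ of \cite{D94,R94}, some finite corner
$\chi M\chi$ is isomorphic to $L(\mathbb F_{2k})$ or to $L(\mathbb F_\infty)$. Normalize
the trace to be $1$ on $\chi$. This corner is generated by a free circular family with at
least $k$ members, which is approximated in distribution by independent Gaussian matrices
\cite{V91}. Let $\zeta$ consist of the first $k$ members. As in Proposition
\ref{prop:transfer}, form the columns $v,w$, lift them to matrices, and apply Theorem
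\ref{thm:matrix}, now with $L=1$. This gives $\|\Pi\zeta\|^2\leq1/4$.

Now let $M=T_1$, and take $k$ from Theorem \ref{thm:matrix} with $\lambda=1/e$,
$\delta=1/324$. Put $x_j=c_j(1)$ and $\zeta=(x_1\xi,\dots,x_k\xi)$, where $\xi$ is the
vacuum. The continuous core $\cN$ is generated by $M$ and a copy of $L^\infty(\mathbb R)$,
in which the functions $u_s(t)=e^{-ist}$ implement $\sigma_s$. It has a normal expectation
$E$ onto $L^\infty(\mathbb R)$ with $E(yg)=\phi(y)g$, and the trace
$\tau=\int E(\cdot)e^t\,dt$ (see \cite{Takesaki}).

For $y,z\in M$, let $\mu$ be the spectral measure of $-\log\Delta_\phi$ associated with the
pair $z\xi$, $y^*\xi$. Then
\[
E(ygz)(t)=\int g(t+\omega)\,d\mu(\omega);
\]
this is clear for $g=u_s$, and follows in general by normality. Let
$h=e^{-t/2}1_{[0,L)}$. By dominated convergence, as $L\to\infty$,
\[
\frac1L\tau(hyhz)=\int\Big(1-\frac{|\omega|}L\Big)_+e^{-\omega/2}\,d\mu(\omega)
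\longrightarrow\langle\Delta_\phi^{1/2}z\xi,y^*\xi\rangle=\langle y\xi z,\xi\rangle .
\]
This replaces Lemma \ref{lem:fejer}. As before, it remains to bound \eqref{eq:dilated} by
$L/4$, where now $\chi=1_{[0,L+1]}$.

The algebra $\cN$ is generated by $L^\infty(\mathbb R)$ and all the $x_j$. The expectation
of a word in these generators is a sum over non-crossing pairings, each evaluated from the
inside out by means of
\begin{align*}
E(x_j^*gx_j)(t)&=\int_0^1g(t+\omega)\,d\omega,\\
E(x_jgx_j^*)(t)&=\int_0^1e^{-\omega}g(t-\omega)\,d\omega .
\end{align*}
Again this follows from the Fock space formula when the functions are of the form $u_s$,
and in general by normality. The first identity also shows that $x_jh\in\chi\cN\chi$.

For the matrix model, let $g$ act on $\ell^2(\mathbb N)$ as the diagonal matrix with
entries $g(\log(i/n))$, $i\geq1$. Let the $X_j(i,i')$ be independent complex Gaussians, of
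variance $1/i$ if $i'\leq i\leq ei'$ and $0$ otherwise. For piecewise continuous $g$, the
diagonal matrices $\E(X_j^*gX_j)$ and $\E(X_jgX_j^*)$ are Riemann sums for the two
integrals above. If $g$ has compact support, then $\frac1n\Tr(g)\to\tau(g)$. The moment
expansion for Gaussian band matrices \cite{S96} therefore yields, as in Proposition
\ref{prop:transfer}, a trace-preserving embedding of $\chi\cN\chi$ into a matrix
ultraproduct that sends $x_jh$ to the class of $X_jh$.

For $1\leq a\leq L$, consider the columns of $X_j$ with $a-1\leq\log(i'/n)<a$. Their
nonzero entries lie in the upper left square of size $n_a=\lceil e^{a+1}n\rceil$, and have
variance at most $9/n_a$. On these columns also $h^2/n\leq9/n_a$. Hence
\[
n^{-1/2}X_jh=9\sum_{a=1}^Ln_a^{-1/2}X^{(a)}_jD_a ,
\]
where $X^{(a)}$ is a Gaussian tuple of size $n_a$, and $D_a$ is a diagonal contraction. We
may choose the realizations so that Theorem \ref{thm:matrix} holds for these tuples. Lift
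$v$ and $w$ to contractions, extend them by zero to the remaining coordinates, and absorb
$D_a$ into $W_a$. Then \eqref{eq:dilated} is at most $81\delta L=L/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ando} T. Ando, \emph{Comparison of norms $|||f(A)-f(B)|||$ and
$|||f(|A-B|)|||$}, Math. Z. \textbf{197} (1988), 403--409.

\bibitem{Connes} A. Connes, \emph{Une classification des facteurs de type III}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{6} (1973), 133--252.

\bibitem{D94} K. Dykema, \emph{Interpolated free group factors}, Pacific J. Math.
\textbf{163} (1994), 123--135.

\bibitem{D97} K. Dykema, \emph{Two applications of free entropy}, Math. Ann. \textbf{308}
(1997), 547--558.

\bibitem{FM} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology,
and von Neumann algebras. II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem{FKV} A. Frieze, R. Kannan and S. Vempala, \emph{Fast Monte-Carlo algorithms for
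finding low-rank approximations}, J. ACM \textbf{51} (2004), 1025--1041.

\bibitem{Ge} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras},
Amer. J. Math. \textbf{119} (1997), 467--485.

\bibitem{Hayes} B. Hayes, \emph{1-bounded entropy and regularity problems in von Neumann
algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem{KV} A. S. Krogager and S. Vaes, \emph{Thin II$_1$ factors with no Cartan
subalgebras}, Kyoto J. Math. \textbf{59} (2019), 815--867.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach spaces}, Springer,
1991.

\bibitem{L87} R. Longo, \emph{Simple injective subfactors}, Adv. Math. \textbf{63} (1987),
152--171.

\bibitem{L89} R. Longo, \emph{Maximal abelian subalgebras with simple normalizer}, Proc.
Amer. Math. Soc. \textbf{107} (1989), 165--168.

\bibitem{Pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey},
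S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique, Exp. No. 5.

\bibitem{Popa} S. Popa, \emph{Constructing MASAs with prescribed properties}, Kyoto J.
Math. \textbf{59} (2019), 367--397.

\bibitem{R94} F. R\u{a}dulescu, \emph{Random matrices, amalgamated free products and
subfactors of the von Neumann algebra of a free group, of noninteger index}, Invent. Math.
\textbf{115} (1994), 347--389.

\bibitem{S96} D. Shlyakhtenko, \emph{Random Gaussian band matrices and freeness with
amalgamation}, Int. Math. Res. Not. (1996), 1013--1025.

\bibitem{S97} D. Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math.
\textbf{177} (1997), 329--368.

\bibitem{S00} D. Shlyakhtenko, \emph{Prime type III factors}, Proc. Natl. Acad. Sci. USA
\textbf{97} (2000), 12439--12441.

\bibitem{Takesaki} M. Takesaki, \emph{Theory of operator algebras. II}, Springer, 2003.

\bibitem{Vaes} S. Vaes, \emph{\'Etats quasi-libres libres et facteurs de type III
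(d'apr\`es D. Shlyakhtenko)}, Ast\'erisque \textbf{299} (2005), 329--350.

\bibitem{V91} D. Voiculescu, \emph{Limit laws for random matrices and free products},
Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{V96} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information
measure in free probability theory. III. The absence of Cartan subalgebras}, Geom. Funct.
Anal. \textbf{6} (1996), 172--199.

\end{thebibliography}

\end{document}
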